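# Sharp dimension estimates on complete Kähler manifolds with nonnegative Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a sharp inequality between the degrees of linearly independent holomorphic functions and the generic vanishing orders of their span, on any complete Kähler manifold $M^m$ with nonnegative Ricci curvature. It gives the Euclidean upper bound for $\dim\mathcal O_d(M)$ after summation over $d$. We prove the Euclidean bound itself, with rigidity, for all integers $d\ge C_0m^3$, and for all integers $d\geq 1$ if $m\le2$ or if the volume growth is not maximal. We also bound the leading coefficient of $\dim\mathcal O_d(M)$ by the asymptotic volume ratio.

## §0 Introduction

Let $M$ be a complete connected noncompact Kähler manifold of complex dimension $m$, and let $r$ be the distance to a point $o\in M$. Let $\mathcal O_d(M)$ be the space of holomorphic functions with $|f|\le C_f(1+r)^d$, and put $\mathcal O_P(M)=\bigcup_d\mathcal O_d(M)$. Yau [Y] asked whether
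$$\dim\mathcal O_d(M)\le\dim\mathcal O_d(\mathbb C^m)\tag{0.1}$$
when the bisectional curvature is nonnegative. Ni [N] proved this under maximum volume growth. Chen–Fu–Yin–Zhu [CFYZ] removed the volume assumption and settled the equality case. Liu [L1] showed that nonnegative holomorphic sectional curvature suffices.

Here we weaken the hypothesis in the other natural direction, to nonnegative Ricci curvature. In this setting Liu [L3] obtained a bound $Cd^m$ under maximum volume growth. Recently Wang [W] obtained the bound $C(m)(1+d)^m$ in general. Neither result gives the Euclidean constant.

Let $k(M)$ be the largest rank, at any point, of a map whose components lie in $\mathcal O_P(M)$.

**Theorem 0.1.** *There is an absolute constant $C_0$ with the following property. Let $M^m$ have nonnegative Ricci curvature, and let $d\ge1$ be an integer. Assume one of the following:*

1. *$m\le2$;*
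2. *$d\ge C_0m^3$;*
3. *$M$ does not have maximum volume growth, or more generally $k(M)<m$.*

*Then (0.1) holds. Equality holds if and only if $M$ is holomorphically isometric to $\mathbb C^m$.*

The degree must be an integer. For $m\ge3$, consider Stenzel's Ricci-flat metric [S] on $\{\sum z_i^2=1\}\subset\mathbb C^{m+1}$. The $z_i$ have degree $\frac m{m-1}<2$, so (0.1) fails for $d=\frac m{m-1}$.

The next result has no restriction on the dimension, the degree or the volume.

**Theorem 0.2.** *Let $M^m$ have nonnegative Ricci curvature. Then for every real $z>0$,*
$$\int_0^z\dim\mathcal O_s(M)\,ds\le\int_0^z\dim\mathcal O_s(\mathbb C^m)\,ds.\tag{0.2}$$
*For every integer $d\ge1$,*
$$\sum_{j=0}^d\dim\mathcal O_j(M)\le\sum_{j=0}^d\dim\mathcal O_j(\mathbb C^m),\tag{0.3}$$
*with equality only for $\mathbb C^m$, and*
$$\dim\mathcal O_d(M)\le\min\Big\{e,\ 1+\frac d{m+1}\Big\}\dim\mathcal O_d(\mathbb C^m).\tag{0.4}$$

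We expect (0.1) to hold for every integer $d$, but we have not proved this. The case $d=1$ follows from Li–Tam [LT]. What remains is the range $m\ge3$, $2\le d<C_0m^3$, $k(M)=m$, where we have only Theorem 0.2.

Write $V_x(R)$ for the volume of the ball $B_x(R)$, and put $V_E(R)=\pi^mR^{2m}/m!$. The asymptotic volume ratio is $\nu=\lim_{R\to\infty}V_o(R)/V_E(R)$. Maximum volume growth means $\nu>0$.

**Theorem 0.3.** *Let $M^m$ have nonnegative Ricci curvature. Then the following limit exists and satisfies*
$$\lim_{d\to\infty}\frac{m!\,\dim\mathcal O_d(M)}{d^m}\le\nu.\tag{0.5}$$
*If $k(M)=m$, then $M$ has maximum volume growth.*

The last assertion is a Ricci curvature counterpart of a conjecture in [N, §3], which Liu [L2] proved for bisectional curvature.

The proofs of (0.1) in [N], [CFYZ] and [L1] all rest on the estimate $\operatorname{ord}_xf\le d$ for $f\in\mathcal O_d(M)$. This estimate is false in our setting. On the quadric above, let $\ell$ define the tangent hyperplane at any point $x$. Then $\ell^{m-1}\in\mathcal O_m(M)$ vanishes to order $2m-2>m$ at $x$. We replace the estimate by the following statement.

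*If $f_i\in\mathcal O_{d_i}(M)$ are linearly independent, then the vanishing orders of their span at a general point add up to at most $\sum d_i$.*

The proof applies the Bochner formula to a Wronskian. On compact manifolds, determinants of jets are used in this way by Datar–Seshadri [DS], who attribute the argument to ChatGPT, and by Lyu–Zhang [LZ]. On a noncompact manifold one has to control the growth of the Wronskian, although Cauchy estimates for higher derivatives are unavailable. To pass from sums of dimensions to a single dimension we use the ring structure, through a Newton–Okounkov body.

The situation for harmonic functions is different. The preprint [O] gives, for every large integer $d$, a three-manifold with nonnegative Ricci curvature on which the harmonic analogue of (0.1) fails.

Section 1 contains the Wronskian estimate. Section 2 derives the inequalities of Theorem 0.2 and constructs the convex body. Theorem 0.3 and the equality case of (0.3) are proved in Section 3, and Theorem 0.1 in Section 4. From now on $\mathrm{Ric}\ge0$, $\Delta$ is the Riemannian Laplacian, and $N(d)=\dim\mathcal O_d(M)$.

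## §1 A Wronskian estimate

Let $\mathcal V\neq0$ be a finite dimensional space of holomorphic functions on $M$, and put
$$\mathcal V_j(x)=\{f\in\mathcal V:\operatorname{ord}_xf\ge j\}.$$
The codimension of $\mathcal V_{j+1}(x)$ is the rank of the $j$-jet map at $x$. Let $n_j$ be its maximum over $M$, let $n_{-1}=0$, and let $l$ be the first index with $n_l=\dim\mathcal V$. Outside a proper analytic subset all these maxima are attained. We call such points *regular* for $\mathcal V$. Define
$$a_j=n_j-n_{j-1},\qquad w_k=\sum_{j\le k}ja_j=\sum_{0\le j<k}(n_k-n_j),\qquad w(\mathcal V)=w_l .$$

**Theorem 1.1.** *If $f_1,\dots,f_n$ is a basis of $\mathcal V$ and $f_i\in\mathcal O_{d_i}(M)$, then*
$$w(\mathcal V)\le d_1+\dots+d_n.\tag{1.1}$$

We use the mean value inequality of Li–Schoen [LS] in the following form. On a complete manifold with $\mathrm{Ric}\ge0$, if $u\ge0$ is continuous and $\log u$ is subharmonic, then
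$$u(x)\le\frac C{V_x(R)}\int_{B_x(R)}u,\tag{1.2}$$
where $C$ depends only on the dimension.

By a *cotensor* we mean a holomorphic section of $H\otimes(T^{*1,0}M)^{\otimes q}$, where $H$ is a fixed finite dimensional Hermitian vector space. The mean curvature of this bundle is nonpositive, since $\mathrm{Ric}\ge0$. The Bochner formula and holomorphicity therefore give
$$\Delta|s|^2\ge2|\nabla s|^2,\qquad\big|\nabla|s|^2\big|^2\le2|s|^2|\nabla s|^2.\tag{1.3}$$
In particular $\log|s|$ is subharmonic.

**Lemma 1.1.** *For a nonzero cotensor $s$ and $0<p\le1$,*
$$\frac1{V_o(R)}\int_{B_o(R)}|s|^{2p-2}|\nabla s|^2\le\frac{C(m,p)}{R^2}\sup_{B_o(2R)}|s|^{2p}.$$

*Proof.* Let $u=(|s|^2+\delta)^p$ and $h=2p^2(|s|^2+\delta)^{p-1}|\nabla s|^2$. By (1.3), $\Delta u\ge h$ and $|\nabla u|^2\le uh$. For a Lipschitz cut-off function $\phi$, integration by parts and Cauchy–Schwarz give $\int\phi^2h\le4\int u|\nabla\phi|^2$. Take the usual cut-off between $B_o(R)$ and $B_o(2R)$, use volume doubling, and let $\delta\to0$. ∎

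We now construct the Wronskians. In a holomorphic chart put
$$D^jf=\sum\partial_{i_1}\cdots\partial_{i_j}f\;dz^{i_1}\otimes\dots\otimes dz^{i_j}.$$
If $\operatorname{ord}_xf\ge j$, then $D^jf(x)$ does not depend on the chart. Let $o_1\le o_2\le\cdots$ be the sequence in which $j$ occurs $a_j$ times. For $0\le k\le l$ and $h_i\in\mathcal V$, define
$$W_k(h_1,\dots,h_{n_k})=\sum_\sigma\operatorname{sgn}(\sigma)\,D^{o_1}h_{\sigma(1)}\otimes\dots\otimes D^{o_{n_k}}h_{\sigma(n_k)}.$$

Fix a Hermitian norm on $\mathcal V$. At a regular point $x$, take an orthonormal basis $\{e_i\}$ such that the $e_i$ with $i>n_{j-1}$ span $\mathcal V_j(x)$. The form $W_k(x)$ vanishes if one of its arguments lies in $\mathcal V_{k+1}(x)$. In $W_k(e_1,\dots,e_{n_k})(x)$, a permutation contributes only if $o_{\sigma(i)}\le o_i$ for all $i$, and this forces $o_{\sigma(i)}=o_i$. Hence
$$W_k(x)=(e_1^*\wedge\dots\wedge e_{n_k}^*)\otimes\bigotimes_{j\le k}\ \bigwedge_{o_i=j}D^je_i(x).\tag{1.4}$$
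This is nonzero and independent of the chart. Since regular points are dense, $W_k$ is a global cotensor with $H=\Lambda^{n_k}\mathcal V^*$.

Define further cotensors inductively by
$$Z_0=W_0,\qquad Z_k=W_k\otimes\bigotimes_{j<k}Z_j^{\otimes(n_k-n_j)}.$$
They do not vanish at regular points. The cotensors $W_k$ and $Z_k$ do not depend on the norm of $\mathcal V$, although their lengths do.

**Lemma 1.2.** *Let $L_0(x)=\sup\{|f(x)|:f\in\mathcal V,\ \|f\|\le1\}$. At every regular point,*
$$|W_k|\le n_k!\,L_0^{n_k}\prod_{j<k}\Big(\frac{|\nabla Z_j|}{|Z_j|}\Big)^{n_k-n_j}.\tag{1.5}$$

*Proof.* Let $L_j$ be the operator norm of $f\mapsto D^jf(x)$ on $\mathcal V_j(x)$. By (1.4), $|W_k|\le n_k!\prod_{j\le k}L_j^{a_j}$. So it suffices to prove
$$L_{j+1}\le L_j\,|\nabla Z_j|/|Z_j|.\tag{1.6}$$

Take coordinates that are unitary at $x$, and let $f\in\mathcal V_{j+1}(x)$ have norm one. Near $x$ the spaces $\mathcal V_{j+1}(z)$ form a holomorphic subbundle of $M\times\mathcal V$. Extend $f$ to a local holomorphic section $z\mapsto f_z$ of it, and put $h_i=\partial f_z/\partial z^i|_{z=x}\in\mathcal V$. Differentiating the identities $(\partial^\alpha f_z)(z)=0$ gives
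$$\partial^\alpha h_i(x)=-\partial_i\partial^\alpha f(x)\qquad(|\alpha|\le j).$$
Thus $h_i\in\mathcal V_j(x)$, and
$$|D^{j+1}f(x)|^2=\sum_i|D^jh_i(x)|^2\le L_j^2\sum_i\operatorname{dist}\big(h_i,\mathcal V_{j+1}(x)\big)^2 .$$

Let $\iota$ denote interior multiplication in the factor $\Lambda^{n_j}\mathcal V^*$ of $Z_j$ that comes from $W_j$. We have $\iota_{f_z}Z_j(z)=0$ identically. Differentiating gives $\iota_{h_i}Z_j=-\iota_f\nabla_iZ_j$ at $x$. By (1.4),
$$\operatorname{dist}\big(h_i,\mathcal V_{j+1}(x)\big)\,|Z_j|=|\iota_{h_i}Z_j|\le|\nabla_iZ_j|.$$
This proves (1.6). ∎

*Proof of Theorem 1.1.* We first show that, for a fixed norm on $\mathcal V$, every $Z_k$ has polynomial growth. By (1.5),
$$|Z_k|\le CL_0^{n_k}\prod_{j<k}|\nabla Z_j|^{n_k-n_j}.$$
This settles the case $w_k=0$. If $w_k>0$, the arithmetic–geometric mean inequality gives
$$|Z_k|^{2/w_k}\le CL_0^{2n_k/w_k}\sum_{j<k}|\nabla Z_j|^2 .$$
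The claim follows by induction from (1.2) and Lemma 1.1 with $p=1$.

We may assume that $w=w(\mathcal V)>0$ and that $o$ is regular. For $R\ge1$, give $\mathcal V$ the norm in which the functions $R^{-d_i}f_i$ are orthonormal. This changes the lengths of the $Z_j$ by at most a fixed power of $R$. So there are positive constants $b,c,C$, independent of $R$, with
$$\sup_{B_o(R)}L_0\le C,\qquad |W_l|(o)\ge cR^{-\sum d_i},\qquad cR^{-b}\le|Z_j|(o)\le\sup_{B_o(2R)}|Z_j|\le CR^b .$$

Put $c_j=(n_l-n_j)/w$, so that $\sum_{j<l}c_j=1$. For $0<p\le1$ let
$$u=|W_l|^{2/w}\prod_{j<l}|Z_j|^{2pc_j}.$$
Then $\log u$ is subharmonic. By (1.5), almost everywhere on $B_o(R)$,
$$u\le C\prod_{j<l}\big(|Z_j|^{2p-2}|\nabla Z_j|^2\big)^{c_j}\le C\sum_{j<l}|Z_j|^{2p-2}|\nabla Z_j|^2 .$$
Now (1.2) and Lemma 1.1 give
$$c'R^{-\frac2w\sum d_i-2pb}\le u(o)\le C'R^{-2+2pb},$$
with $c',C'>0$ independent of $R$. Letting $R\to\infty$ yields $\frac1w\sum d_i\ge1-2pb$. Finally let $p\to0$. ∎

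## §2 Dimension estimates I

Let $\lambda_i=\inf\{d\ge0:N(d)\ge i\}$. For every $\epsilon>0$, and every $n$ with $\lambda_n<\infty$, there are linearly independent $f_i\in\mathcal O_{\lambda_i+\epsilon}(M)$, $1\le i\le n$. For $x\in\mathbb R^m_{\ge0}$ we write $|x|=\sum x_i$.

**Theorem 2.1.** *Let $k=k(M)$. For every $z>0$,*
$$\int_0^zN(s)\,ds=\sum_i(z-\lambda_i)_+\le\sum_{\alpha\in\mathbb Z_{\geq0}^k}(z-|\alpha|)_+=\int_0^z\dim\mathcal O_s(\mathbb C^k)\,ds.\tag{2.1}$$

*Proof.* Let $f_i\in\mathcal O_{d_i}(M)$ be a basis of a finite dimensional space $\mathcal V$. Choose a regular point $x$ at which some $\varphi_1,\dots,\varphi_k\in\mathcal O_P(M)$ have independent differentials. Complete the functions $\varphi_i-\varphi_i(x)$ to a coordinate system.

By the maximality of $k$, every $f\in\mathcal V$ depends only on the first $k$ coordinates near $x$. So $a_j$ is at most the number of monomials of degree $j$ in $k$ variables. By Theorem 1.1,
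$$\sum_i(z-d_i)\le\sum_ja_j(z-j)\le\sum_{\alpha\in\mathbb Z_{\geq0}^k}(z-|\alpha|)_+.\tag{2.2}$$
Taking $d_i=d$ and $z=d+1$ shows that $N(d)<\infty$. Now take $d_i=\lambda_i+\epsilon$ for the indices with $\lambda_i<z$, and let $\epsilon\to0$. ∎

*Proof of the inequalities in Theorem 0.2.* Inequality (0.2) follows from (2.1). Since $N$ is nondecreasing, taking $z=d+1$ gives
$$\sum_{j=0}^dN(j)\le\binom{k(M)+d+1}{k(M)+1},\tag{2.3}$$
which implies (0.3).

Put $\theta=d/(m+1)$. Taking $z=d+j$ for an integer $j\geq1$ gives
$$jN(d)\le\binom{m+d+j}{m+1}\le\binom{m+d}m(1+\theta)\Big(1+\frac1\theta\Big)^{j-1}.$$
The choice $j=1$ gives the factor $1+\theta$ in (0.4). Now choose $j=\lfloor\theta\rfloor+1$. The function $(1+t)^jt^{1-j}$ increases on $[j-1,j]$, so the resulting factor is at most $(1+1/j)^j<e$. ∎

Since $N(0)\geq1$, (2.3) also has the following consequence.

**Corollary 2.1.** *If $k(M)<m$, then $N(d)<\binom{m+d}m$ for every integer $d\ge1$.*

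Taking $z=2d$ in (2.1) shows that $N(d)=O(d^{k(M)})$. So Theorem 0.3 is also immediate when $k(M)<m$.

For the remaining case we need a definition. Let $\mathbf e_1,\dots,\mathbf e_m$ be the standard basis of $\mathbb R^m$. A set $K\subset\mathbb R_{\ge0}^m$ is *Borel-fixed* if
$$x+t(\mathbf e_p-\mathbf e_q)\in K\quad\text{whenever }x\in K,\ p<q,\ 0\le t\le x_q .$$
A *convex body* is a compact convex set with nonempty interior.

**Proposition 2.1.** *Assume $k(M)=m$. There are a Borel-fixed convex body $Q\subset\mathbb R^m_{\ge0}$ containing $0$, and sets $E_j\subset jQ\cap\mathbb Z^m$ for integers $j\ge1$, such that*
$$\#E_j=N(j),\qquad\sum_{\alpha\in E_j}|\alpha|\le jN(j),\qquad\lim_{d\to\infty}\frac{N(d)}{d^m}=\operatorname{vol}Q,\tag{2.4}$$
$$\int_Q|x|\,dx\le\frac m{m+1}\operatorname{vol}Q.\tag{2.5}$$

*Proof.* Take coordinates centered at a point that is regular for all the spaces $\mathcal O_j(M)$. For $f\ne0$, let $\operatorname{val}(f)$ be the lexicographically largest exponent in the lowest homogeneous part of $f$. Put $E_j=\operatorname{val}(\mathcal O_j(M)\setminus\{0\})$. Then
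$$\#E_j=N(j),\qquad\sum_{\alpha\in E_j}|\alpha|=w(\mathcal O_j(M)),\qquad E_i+E_j\subset E_{i+j}.$$
Every $E_j$ contains $0$. Since $k(M)=m$, it also contains all the $\mathbf e_i$ when $j$ is large. Let $Q$ be the closure of $\bigcup_j E_j/j$. It is convex and has nonempty interior.

By Galligo's theorem [E, §15.9], in characteristic zero the generic initial ideal of a homogeneous ideal is stable under replacing a factor $z_q$ by $z_p$ with $p<q$. For each $j$ and $k$, apply this to the ideal generated by the lowest parts of degree $k$ of elements of $\mathcal O_j(M)$. There are countably many such ideals. After a very general linear change of coordinates, every $E_j$ is therefore stable under $\alpha\mapsto\alpha+\mathbf e_p-\mathbf e_q$ whenever $p<q$ and $\alpha_q>0$. By approximation, $Q$ is Borel-fixed.

The semigroup $\{(\alpha,j):\alpha\in E_j\}$ generates $\mathbb Z^{m+1}$ as a group. By [KK, Theorem 1.6], for each compact $Q'\subset\operatorname{int}Q$ we have $jQ'\cap\mathbb Z^m\subset E_j$ for all large $j$. Together with (0.4), this shows that $Q$ has finite volume, so $Q$ is bounded. It also shows that
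$$j^{-m}\sum_{\alpha\in E_j}\psi(\alpha/j)\to\int_Q\psi$$
for every continuous function $\psi$.

Apply Theorem 1.1 to a basis adapted to $\mathcal O_0(M)\subset\dots\subset\mathcal O_j(M)$. This gives
$$\sum_{\alpha\in E_j}|\alpha|\le jN(j)-\sum_{i=0}^{j-1}N(i),$$
which completes the proof of (2.4). Dividing by $j^{m+1}$ and letting $j\to\infty$ gives (2.5). ∎

**Remark.** For line bundles on projective varieties, the Borel-fixed shape of such bodies was observed by Fulger–Lozovanu [FL].

## §3 The volume growth

For $t>0$ put $\varphi=r^2/4t$ and
$$\beta_t(x)=\sup\Big\{|f(x)|^2e^{-\varphi(x)}:f\in\mathcal O_P(M),\ \int_M|f|^2e^{-\varphi}=1\Big\}.$$
Theorem 0.3 will follow from two lemmas on $\beta_t$.

**Lemma 3.1.** *(a) We have $\beta_t(x)\le C(m)/V_x(\sqrt t)$.*

*(b) Assume $\nu>0$. For each $\epsilon>0$ there is $\delta=\delta(m,\nu,\epsilon)>0$ such that*
$$V_x(\sqrt t/\delta)\ge(1-\delta)V_E(\sqrt t/\delta)\quad\Longrightarrow\quad\beta_t(x)\le(1+\epsilon)(4\pi t)^{-m}.$$

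*Proof.* Let $u=\log|f|^2-\varphi$, with $\int e^u=1$. By Laplacian comparison, $\Delta u\ge-m/t$ in the sense of distributions. So $u(x)+ms^2/2t$ is subharmonic on $M\times\mathbb R$, where $s$ is the coordinate on $\mathbb R$. Applying (1.2) to its exponential on a ball of radius $\sqrt t$ proves (a).

For (b), rescale the metric so that $4\pi t=1$. By (a), $u\le A$ for some $A=A(m,\nu)\geq0$. The function $v=A-u$ is nonnegative and satisfies $\Delta v\le m/t$. If $H$ is the heat kernel, it follows that
$$\int_M H(x,y,t)v(y)\,dy\le v(x)+m.$$
Indeed, one applies the maximum principle to the truncations $\min(v,k)$ on an exhaustion of $M$.

Let $\rho=\operatorname{dist}(x,\cdot)$ and $G=e^{-\pi\rho^2}$. By Cheeger–Yau [CY], $H(x,\cdot,t)\ge G$. Put $\mu=\int G$ and $\mu'=\int\pi\rho^2G$. The elementary inequality $Gu\le e^u+G\log G-G$ now gives
$$u(x)\le A(1-\mu)+m+\int Gu\le(A+1)(1-\mu)+m-\mu'.$$
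On $\mathbb C^m$ we have $\mu=1$ and $\mu'=m$.

The areas of the spheres about $x$ are at most the Euclidean ones. Under the hypothesis of (b), Bishop–Gromov comparison shows that they tend to the Euclidean ones in $L^1_{loc}[0,\infty)$ as $\delta\to0$, uniformly in $x$ and $M$. Hence $\mu\to1$ and $\mu'\to m$, which proves (b). ∎

**Lemma 3.2.** *For each $\epsilon>0$ there are $R_0$ and $s_0$ such that, if $R\ge R_0$ and $s=R^2/4t\ge s_0$, then*
$$\int_{B_o(R)}\beta_t\le(\nu+\epsilon)\frac{s^m}{m!}.$$

*Proof.* Consider sequences with $R_i\to\infty$ and $s_i=R_i^2/4t_i\to\infty$. After passing to a subsequence, $(M,R_i^{-2}g,o)$ converges to a pointed metric space. It suffices to show that
$$\limsup_i\ m!\,s_i^{-m}\int_{B_o(R_i)}\beta_{t_i}\le\nu.$$

Let $B$ be the closed unit ball of the limit space. We use the following results of Cheeger–Colding [CC, Theorems 2.1, 3.1 and 5.9].

- If $\nu=0$, then $\mathcal H^{2m}(B)=0$.
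- If $\nu>0$, then the rescaled volumes of balls converge to the $\mathcal H^{2m}$-measures of the limit balls. Moreover, $\mathcal H^{2m}(B_y(\sigma))/V_E(\sigma)\to1$ as $\sigma\to0$ for $\mathcal H^{2m}$-almost every $y$.

Fix $\eta>0$. If $\nu=0$, put $F=B$. If $\nu>0$, take $\delta=\delta(m,\nu,\eta)$ from Lemma 3.1 and put
$$F=\{y\in B:\mathcal H^{2m}(B_y(\sigma))\le(1-\delta)V_E(\sigma)\},$$
with $\sigma$ so small that $\mathcal H^{2m}(F)<\eta$.

In both cases $F$ is compact. It is covered by finitely many open balls whose radii satisfy $\sum\rho_k^{2m}\le C(m)\eta$. Let $F_i\subset M$ be the union of the corresponding balls of radii $2\rho_kR_i$.

On any ball of radius $\rho\ge\sqrt t$, Lemma 3.1(a) and Bishop–Gromov comparison give $\int\beta_t\le C(m)(\rho^2/t)^m$. Hence $\int_{F_i}\beta_{t_i}\le C(m)\eta s_i^m$ for large $i$.

If $\nu=0$, then $F_i\supset B_o(R_i)$ for large $i$. If $\nu>0$ and $i$ is large, volume convergence shows that
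$$V_x(\sigma R_i)\ge(1-\delta)V_E(\sigma R_i)\quad\text{for all }x\in B_o(R_i)\setminus F_i.$$
Since $\sqrt{t_i}/\delta\le\sigma R_i$ for large $i$, Lemma 3.1(b) applies at these points. Their contribution to the integral is at most
$$(1+\eta)\frac{V_o(R_i)}{(4\pi t_i)^m}=(1+\eta)(\nu+o(1))\frac{s_i^m}{m!}.$$
Now let $\eta\to0$. ∎

*Proof of Theorem 0.3.* We may assume $k(M)=m$. By Proposition 2.1, the limit in (0.5) exists and equals $\kappa=m!\operatorname{vol}Q>0$. It remains to show that $\kappa\le\nu$. As in Li [Li], we choose the scale by means of a Gram determinant.

Fix $z>0$, and let $\lambda_1,\dots,\lambda_n$ be the $\lambda_i$ less than $z$. Choose independent $f_i\in\mathcal O_{\lambda_i+1}(M)$, and put
$$D(t)=\det\Big(\int_Mf_i\bar f_je^{-\varphi}\Big).$$
Hadamard's inequality and volume comparison give $D(t)\le Ct^{\sum(\lambda_i+1+m)}$ for $t\ge1$.

Let $b_t=\sum|e_i|^2e^{-\varphi}$, where $\{e_i\}$ is an $L^2(e^{-\varphi})$-orthonormal basis of the span of the $f_i$. Then
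$$b_t\le\beta_t,\qquad\int_M b_t=n,\qquad t\frac d{dt}\log D=\int_M\varphi\, b_t .$$
So there are arbitrarily large $t$ with $\int\varphi\, b_t\le\sum(\lambda_i+m+2)$. For such $t$, Lemma 3.2 gives
$$\begin{aligned}\int_0^zN(s)\,ds-(m+2)n&\le\int_M(z-\varphi)b_t\le\int_M(z-\varphi)_+\beta_t\\&=\int_0^z\Big(\int_{B_o(\sqrt{4ts})}\beta_t\Big)ds\le(\nu+\epsilon)\Big(\frac{z^{m+1}}{(m+1)!}+\frac{s_0^{m+1}}{m!}\Big).\end{aligned}$$
As $z\to\infty$, the left side is $(\kappa+o(1))z^{m+1}/(m+1)!$. Hence $\kappa\le\nu+\epsilon$ for every $\epsilon>0$. ∎

**Corollary 3.1.** *If the limit in (0.5) is at least $1$, or if equality holds in (0.3) for some $d\ge1$, then $M$ is holomorphically isometric to $\mathbb C^m$.*

*Proof.* In the first case $\nu=1$. By the rigidity in Bishop's theorem, $M$ is $\mathbb R^{2m}$ with a parallel complex structure.

In the second case, apply (2.2) with $z=d+1$ to a basis adapted to $\mathcal O_0(M)\subset\dots\subset\mathcal O_d(M)$. Its left side equals $\sum_{j\le d}N(j)$. Equality in (0.3) therefore forces $a_j=\binom{m-1+j}j$ for all $j\le d$.

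So at a regular point, every monomial of degree at most $d$ is the lowest part of an element of $\mathcal O_d(M)$. Taking products gives $N(jd)\ge\binom{m+jd}m$ for all $j$, and we are in the first case. ∎

## §4 Dimension estimates II: the Euclidean bound

What remains is a statement about lattice points. Let $S=\{x\in\mathbb R^m_{\ge0}:|x|\le1\}$. For an integer $d\ge1$ put
$$N_0=\binom{m+d}m,\qquad\theta=\frac d{m+1}.$$
The average of $|x|$ equals $d-\theta$ both over $dS$ and over its $N_0$ lattice points. We take $C_0=2\cdot10^9$ and make no attempt to optimize it.

**Theorem 4.1.** *Assume that $m\le2$ or $d\ge C_0m^3$. Let $K\subset\mathbb R^m_{\ge0}$ be a Borel-fixed convex body containing $0$, and let $E\subset K\cap\mathbb Z^m$. Suppose that*
$$\int_K|x|\,dx\le(d-\theta)\operatorname{vol}K,\qquad\sum_{\alpha\in E}|\alpha|\le d\,\#E,\qquad\#E\ge N_0.\tag{4.1}$$
*Then $K=dS$.*

The case $m=1$ is immediate, so let $m\ge2$. We use the unimodular coordinates $s=|x|$ and $y_i=x_i+\dots+x_m$ for $2\le i\le m$. The slice of the orthant at level $s$ is the simplex
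$$T_s=\{s\ge y_2\ge\dots\ge y_m\ge0\},\qquad\operatorname{vol}T_s=A_0(s):=\frac{s^{m-1}}{(m-1)!}.$$
Let $K_s\subset T_s$ be the slice of $K$, and put
$$A(s)=\operatorname{vol}K_s,\qquad v=A/A_0,\qquad U=A_0-A.$$
Since $K$ is convex and contains $0$, the function $v$ is nonincreasing. Hence $U$ is nondecreasing. By Brunn–Minkowski, $A^{1/(m-1)}$ is concave on its support.

Put
$$X=\operatorname{vol}(K\setminus dS)=\int_d^\infty A,\qquad Y=\operatorname{vol}(dS\setminus K)=\int_0^dU.$$
The integral of $|x|-d+\theta$ is zero over $dS$ and nonpositive over $K$. Subtracting the two integrals gives
$$\theta(Y-X)\ge\int_0^d(d-s)U(s)\,ds.\tag{4.2}$$
In particular $X\le Y$, so it suffices to prove that $Y=0$.

*Proof of Theorem 4.1 for $m=2$.* Let $\tau=\max_K|x|$ and $J=\lfloor\tau\rfloor$. If $J\le d$, then $E$ consists of all the lattice points of $dS$, and so $Y=0$. Suppose instead that $J=d+t$ with $t\ge1$.

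The function $A$ is concave on $[0,\tau]$, with $0\le A(s)\le s$. It is not linear, since otherwise the average of $|x|$ over $K$ would be $2\tau/3>2d/3$. Hence
$$p:=\frac{2\operatorname{vol}K}\tau<\tau,\qquad JA(J)<2\operatorname{vol}K.$$

Let $\tilde A$ be the piecewise linear function whose graph joins $(0,0)$, $(p,p)$ and $(\tau,0)$. The difference $A-\tilde A$ has integral zero. It is nonpositive on $[0,p]$, concave on $[p,\tau]$, and nonnegative at $\tau$. So it is nonpositive up to some point and nonnegative afterwards, which gives $\int sA\ge\int s\tilde A$.

By (4.1), it follows that $(p+\tau)/3\le2d/3$. Therefore
$$\operatorname{vol}K\le\frac{\tau(2d-\tau)}2\le\frac{d^2-t^2}2,\qquad A(J)<d-t.$$
The trapezoidal rule for the concave function $A$ now gives
$$\#E\le\sum_{k=0}^J(A(k)+1)\le\operatorname{vol}K+\frac{A(J)}2+J+1<N_0-\frac{t(t-1)}2 .$$
This contradicts (4.1). ∎

From now on let $m\ge3$ and $d\ge C_0m^3$, so that $\sqrt\theta>3\cdot10^4\,m$. Suppose that $Y>0$, and put $L=Y/A_0(d)$. We shall show that $K$ omits more lattice points inside $dS$ than it gains outside.

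We record one estimate for use in the next two lemmas:
$$A(d-3L)\ge\tfrac12A_0(d)\qquad\text{if }L<\theta/20.\tag{4.3}$$
Indeed, in this case $A_0(d-3L)\ge(1-3mL/d)A_0(d)\ge\frac{17}{20}A_0(d)$. By monotonicity, $U(d-3L)\le Y/(3L)=\frac13A_0(d)$.

**Lemma 4.1.** *The number of lattice points in $dS\setminus K$ is at least $X+Y/(4\sqrt\theta)$.*

*Proof.* The Borel-fixed property implies that
$$y\in K_s,\quad y'\in T_s,\quad y_i'\le y_i\ \text{ for all } i\quad\Longrightarrow\quad y'\in K_s.\tag{4.4}$$
To see this, lower $y_m,y_{m-1},\dots,y_2$ in turn. Each step moves mass from some $x_i$ to $x_{i-1}$.

For an integer $k$, rounding all coordinates up therefore maps $T_k\setminus K_k$ into itself. Each fiber of this map has volume at most $1$. So the number of lattice points in question is at least
$$P:=\sum_{k=1}^dU(k)\ge Y.$$
Since $U\le U(d)$ on $[0,d]$, (4.2) gives
$$Y-X\ge\frac{Y^2}{2\theta U(d)}.\tag{4.5}$$
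We distinguish three cases.

*Case 1: $L\ge\theta/20$.* Since $U(d)\le A_0(d)$, (4.5) gives $Y-X\ge Y/40$. This suffices.

*Case 2: $L<\theta/20$ and $v(d)\le1/8$.* By (4.3) and the log-concavity of $A$,
$$A(s)\le\tfrac18A_0(d)\,4^{-(s-d)/(3L)}\qquad(s\ge d).$$
Hence $X\le3Y/(8\log4)<Y/3$. This also suffices.

*Case 3: $v(d)>1/8$.* We claim that, for $1\le k\le d$ and $s\in[k-1,k]$,
$$U(k)-U(s)\ge\frac{k-s}{16}\big(U(k)-U(k-1)\big).\tag{4.6}$$
For $k=1$ this follows from $U(s)\le sU(1)$.

Let $k\ge2$. Since $A^{1/(m-1)}$ is concave in $s$, the function $v^{1/(m-1)}$ is concave in $1/s$, and hence so is $\log v$. Write $\frac1s=\frac\gamma{k-1}+\frac{1-\gamma}k$, where $\gamma=(k-s)(k-1)/s\ge(k-s)/2$. Using $\frac18<v(k)\le v(k-1)\le1$, we obtain
$$v(s)-v(k)\ge\gamma\,v(k)\log\frac{v(k-1)}{v(k)}\ge\frac{k-s}{16}\big(v(k-1)-v(k)\big).$$
We also have $A_0(s)\ge A_0(k-1)$, and by convexity $A_0(k)-A_0(s)\ge(k-s)(A_0(k)-A_0(k-1))$. Substituting these three bounds into
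$$U(k)-U(s)=(A_0(k)-A_0(s))(1-v(k))+A_0(s)(v(s)-v(k))$$
proves (4.6).

Integrating (4.6) and summing over $k$ gives $P-Y\ge U(d)/32$. Together with (4.5), this yields
$$P-X\ge\frac{U(d)}{32}+\frac{Y^2}{2\theta U(d)}\ge\frac Y{4\sqrt\theta}.\qquad∎$$

**Lemma 4.2.** *There is a point $\xi\in K$ with $0\le d-|\xi|\le20L$ and $\xi_i\ge\theta/256$ for all $i$.*

*Proof.* Suppose first that $L<\theta/20$. Let $s_1=d-3L\ge m\theta$, and let $\xi$ be the barycenter of $K_{s_1}$. The set $\{x_i\le s_1/(4m)\}$ occupies at most a quarter of $T_{s_1}$. By (4.3), $K_{s_1}$ occupies at least half of $T_{s_1}$. Hence $\xi_i\ge s_1/(8m)\ge\theta/8$.

Now suppose that $L\ge\theta/20$, and let $\xi$ be the average of the points of $E$. Then $|\xi|\le d$ by (4.1). Since $\#E\ge N_0$, we also have $|\xi|\ge d-\theta\ge d-20L$. Again by (4.1),
$$\sum_{\alpha\in E}(|\alpha|-d)_+\le\sum_{\alpha\in E}(d-|\alpha|)_+\le\theta N_0.$$
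So at least half of the points of $E$ satisfy $|\alpha|\le d+2\theta$. The number of such points with a prescribed value of $\alpha_i$ is at most
$$\binom{m-1+\lfloor d+2\theta\rfloor}{m-1}\le e^2\binom{m-1+d}{m-1}\le\frac{8N_0}\theta .$$
Thus at most $(\theta/64+1)\cdot8N_0/\theta\le N_0/4$ of them have $\alpha_i<\theta/64$. It follows that at least a quarter of the points of $E$ have $\alpha_i\ge\theta/64$. Hence $\xi_i\ge\theta/256$. ∎

**Lemma 4.3.** *The number of lattice points in $K\setminus dS$ is at most $X+7000\,mY/\theta$.*

*Proof.* Let $\xi$ be as in Lemma 4.2. Put $\lambda=256/\theta$ and $\sigma(s)=(1-\lambda)s+\lambda|\xi|$. The cube $y(\xi)-[0,1/\lambda]^{m-1}$ lies in $T_{|\xi|}$, because every $\xi_i$ is at least $1/\lambda$. By (4.4), it lies in $K_{|\xi|}$.

Let $q_k$ be the number of lattice points of $K_k$. By convexity,
$$K_{\sigma(k)}\supset(1-\lambda)K_k+\lambda K_{|\xi|}.$$
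The right side contains $q_k$ cubes of side $1-\lambda$ with disjoint interiors. Hence $q_k\le(1-\lambda)^{1-m}A(\sigma(k))$.

For $k>d$ and $s\in[k-1,k]$, the monotonicity of $v$ gives $A(\sigma(k))\le(1+1/d)^{m-1}A(\sigma(s))$. Moreover $d-\sigma(d)\le20\lambda L$. Therefore
$$\sum_{k>d}q_k\le\frac{(1+1/d)^{m-1}}{(1-\lambda)^m}\int_{\sigma(d)}^\infty A\le e^{3m\lambda}(X+20\lambda Y).$$
Since $3m\lambda\le1$, $m\ge3$ and $X\le Y$, this is at most $X+26m\lambda Y\le X+7000\,mY/\theta$. ∎

*Proof of Theorem 4.1 for $m\ge3$.* If $Y>0$, Lemmas 4.1 and 4.3 give
$$\#E\le N_0-Y\Big(\frac1{4\sqrt\theta}-\frac{7000\,m}\theta\Big)<N_0,$$
because $\sqrt\theta>3\cdot10^4\,m$. This contradicts (4.1). ∎

*Proof of Theorem 0.1.* Suppose that $N(d)\ge\binom{m+d}m$. We must show that $M$ is $\mathbb C^m$. By Corollary 2.1, $k(M)=m$. By Theorem 0.3, $M$ then has maximum volume growth. So we are in case 1 or case 2 of the theorem.

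By Proposition 2.1, the body $K=dQ$ and the set $E=E_d$ satisfy (4.1). Theorem 4.1 gives $Q=S$. The limit in (0.5) therefore equals $1$, and Corollary 3.1 shows that $M$ is holomorphically isometric to $\mathbb C^m$. ∎
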